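\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\Map}{\mathrm{Map}_*}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Banach spaces whose linear groups have prescribed homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every sequence of countable abelian groups is the sequence of homotopy groups $\pi_n(GL(X))$, $n\geq 1$, for some separable real Banach space $X$. Moreover, the invertible group of every separable unital Banach algebra is homotopy equivalent to the linear group of a separable Banach space.
\end{abstract}

\maketitle

\section{Introduction}

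Let $X$ be a Banach space over $\K=\mathbb R$ or $\mathbb C$. The \emph{linear group} $GL(X)$ is the group of invertible operators on $X$, with the norm topology. Its homotopy groups measure the possible twisting of vector bundles with fibre $X$: such a bundle over the sphere $S^{n+1}$ is obtained by gluing two trivial bundles along a map $S^n\to GL(X)$. Since $GL(X)$ is a topological group, $\pi_n(GL(X))$ is abelian for every $n\geq 1$.

N. Kuiper \cite{Ku} proved that the linear group of an infinite dimensional Hilbert space is contractible. D. Arlt \cite{Ar} and G. Neubauer \cite{N} obtained the same conclusion for $c_0$ and $\ell_p$. A. Douady \cite{D} found that $GL(c_0\oplus\ell_2)$ is not connected, because its elements carry a Fredholm index. B. Mityagin and I. Edelstein \cite{ME} showed that $GL(J^n)$, where $J$ is the James space, has the homotopy type of $GL_n(\K)$. These results are surveyed in \cite{Mi}.

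Further examples come from spaces on which the operators are known modulo a small ideal, such as those of W. T. Gowers and B. Maurey \cite{GM} and the spaces of P. Motakis \cite{Mo} with Calkin algebra $C(K)$. The $K$-theory of the algebra of operators has also been computed for many spaces, in particular by N. Laustsen \cite{L1}. It describes the limit of the groups $GL(X^n)$, whose homotopy groups are periodic by Bott's theorem, and it does not determine $GL(X)$.

\medskip

These examples lead to a realization problem: which sequences of groups are the homotopy groups of some $GL(X)$? We solve it for real spaces and countable groups in degrees $n\geq1$, where commutativity turns out to be the only restriction (Corollary \ref{groups}). More precisely, for every infinite loop space $M$ with countable homotopy groups there is a separable Banach space $X$, over either field, such that
\[
GL(X)\simeq \K^\times\times M \qquad\text{and}\qquad GL(X)/\K^\times\simeq M
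\]
(Theorem \ref{loop}). None of this homotopy is seen by $K$-theory, since our spaces satisfy $GL(X^n)\simeq GL_n(\K)$ for all $n\geq 2$.

\medskip

One could try to obtain such a result by prescribing the Calkin algebra. The difficulty is that the invertible compact perturbations of the identity form a group with the homotopy groups of the stable orthogonal or unitary group \cite{Ge}, and these enter the computation in infinitely many degrees. We work instead modulo the weakly compact operators, as in the case of the James space, and make this ideal large enough for Kuiper's argument to apply. In this way we associate to every separable unital Banach algebra $A$ a separable Banach space $X_A$ such that $GL(X_A)$ is homotopy equivalent to the invertible group of $A$ (Theorem \ref{main}). It then remains to build suitable algebras.

\medskip

Our construction uses several known ideas. Spaces with a prescribed quotient $Y^{**}/Y$ are due to J. Lindenstrauss \cite{Li}. We use the model of S. Bellenot \cite{Be}, with the quadratic variation replaced by other norms as in \cite{BHO}. The action of operators on $Y^{**}/Y$ is studied in \cite{GST}, and the idea of restricting this action by means of James spaces built on incomparable Lorentz spaces is due to C. Read \cite{R}. The description of an algebra by finitely many invariant subspaces goes back to S. Brenner \cite{Br}. Our algebras are inductive limits of algebras of matrix valued functions in which the dimension of the base grows with the size of the matrices, as in the work of J. Villadsen \cite{V}. Here the connecting maps are chosen to realize the Freudenthal suspension.

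\section{Construction of the space $X_A$}

Throughout this section and the next one, $A$ is a separable Banach algebra over $\K$ with a unit of norm one. The space $X_A$ will be the direct sum of a James type space $Y$, whose bidual remembers $A$, and a reflexive space $R$.

\subsection{Basic notation}

We write $\cL(X)$ for the algebra of bounded operators on $X$, $\cW(X)$ for the closed ideal of weakly compact operators, and $A^\times$ for the invertible group of $A$. If $I$ is a Banach algebra, $I^+=\K 1\oplus I$ is its unitization and $G(I)$ is the group of invertible elements of $I^+$ which lie in $1+I$. The symbol $\simeq$ denotes homotopy equivalence and $\cong$ denotes isomorphism.

Two facts about an open subset $O$ of a Banach space will be used. First, $O$ has the homotopy type of a CW complex, so that Whitehead's theorem applies to it \cite{P}. Second, every map from a compact polyhedron into $O$ is uniformly close, and hence homotopic, to a piecewise affine map. Both apply to $A^\times$ and, after a translation, to $G(I)$.

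\subsection{Six seminorms and six weights}

Fix a dense sequence $(a_n)$ in the unit ball of $A$. Let $W=\ell_1(A)$, and let $A$ act on $W$ and on $Z=W\oplus W$ by left multiplication of all coordinates. Let $U_1$ and $U_2$ be the forward and backward shifts on $W$, and put $U_3(w_n)_n=(w_na_n)_n$. For $z=(u,v)\in Z$ define
\[
p_1(z)=\|u\|,\quad p_2(z)=\|v\|,\quad p_3(z)=\|v-u\|,\quad p_{3+l}(z)=\|v-U_lu\|\quad(l=1,2,3).
\]
We give $Z$ the norm $\max_i p_i$ and write $N_i=\ker p_i$. The operators $U_l$ commute with the action of $A$, so $p_i(az)\leq\|a\|p_i(z)$. The action identifies $A$ isometrically with a subalgebra of $\cL(Z)$.

\begin{lem}\label{six}
If $T\in\cL(Z)$ and $TN_i\subseteq N_i$ for $1\leq i\leq 6$, then $T\in A$.
\end{lem}

\begin{proof}
The invariance of $N_1,N_2,N_3$ gives $T=S\oplus S$ with $S\in\cL(W)$. The invariance of the other three subspaces says that $S$ commutes with $U_1,U_2,U_3$. In particular $S$ commutes with $1-U_1U_2$, the projection onto the first coordinate, and so it acts on that coordinate by some $s\in\cL(A)$. Since $SU_1=U_1S$, it acts by $s$ on every coordinate. Finally $SU_3=U_3S$ gives $s(a_n)=s(1)a_n$ for all $n$. Hence $s$ is left multiplication by $s(1)$.
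\end{proof}

Next we choose six positive non-increasing sequences $(w^i_k)_{k\geq1}$. Start with $k_0=1$ and $w_1^i=1$. Suppose that they are defined up to $k_{r-1}$, and let $i\equiv r \pmod 6$. Take $k_r$ with
\[
(k_r-k_{r-1})\,w^i_{k_{r-1}}\geq r(k_{r-1}+1).
\]
For $k_{r-1}<k\leq k_r$ put $w^i_k=w^i_{k_{r-1}}$, and put $w^l_k=\min\{w^l_{k_{r-1}},1/k_r\}$ if $l\neq i$.

For a finite family $t$ of scalars, let $(t_k^*)$ be the non-increasing rearrangement of their moduli, and define
\[
\|t\|_{(i)}=\Big(\sum_k w^i_k(t^*_k)^2\Big)^{1/2},\qquad \phi_i(n)=\Big(\sum_{k\leq n}w^i_k\Big)^{1/2}.
\]
These Lorentz norms are monotone and symmetric, and they lie between the $\ell_\infty$ and the $\ell_1$ norms. Writing $\sqcup$ for the concatenation of families, we have:
\begin{itemize}
\item[(L1)] $\|t\sqcup t'\|_{(i)}^2\leq\|t\|_{(i)}^2+\|t'\|_{(i)}^2$.
\item[(L2)] The quotient $\phi_i(n)/\max_{l\neq i}\phi_l(n)$ is unbounded in $n$.
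\item[(L3)] If $\inf_r\|t^r\|_{(i)}>0$, then $\sup_n\|t^1\sqcup\dots\sqcup t^n\|_{(i)}=\infty$.
\end{itemize}
Property (L1) holds because the weights are non-increasing. For (L2), note that $\phi_i(k_r)^2\geq r(k_{r-1}+1)\geq r\phi_l(k_r)^2$ when $r\equiv i$ and $l\neq i$. In particular $\phi_i(n)\to\infty$. If (L3) failed, the concatenation $t$ of all the $t^r$ would therefore be a null sequence with $\sum_k w_k^i(t_k^*)^2<\infty$. The sequences $(t^r)^*$ would be dominated by $t^*$ and tend to zero pointwise, so $\|t^r\|_{(i)}\to0$ by dominated convergence.

\subsection{Definition of the norm}

Choose finite dimensional subspaces $\{0\}=Z_0\subseteq Z_1\subseteq\cdots$ of $Z$ whose union is dense in $Z$, contains a dense subset of each $N_i$, and is invariant under each $a_n$.

A \emph{system} is a finite set $\cS$ of pairs of integers $(m_k,n_k)$ with $0\leq m_1<n_1\leq m_2<n_2\leq\cdots$. For a sequence $x=(x_n)_{n\geq0}$ with $x_n\in Z_n$ we put
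\[
\Delta_i(x,\cS)=\big(p_i(x_n-x_m)\big)_{(m,n)\in\cS},\qquad
\|x\|=\max_i\sup_{\cS}\|\Delta_i(x,\cS)\|_{(i)}.
\]
Since $x_0=0$, we have $\|x_n\|\leq\|x\|$. The sequences of finite norm form a Banach space $\widetilde Y$, and we let $Y$ be the closure in $\widetilde Y$ of the finitely supported ones. For an interval $J$ of positive integers, $P_Jx$ is the sequence which equals $x$ on $J$ and vanishes elsewhere. We denote by $v_N(x)$ the supremum defining $\|x\|$, restricted to the systems contained in $[N,\infty)$.

For a finite family $(x^r)$ in $Y$ we also define
\[
\tn{(x^r)}=\max_i\sup_{(\cS_r)}\Big\|\bigsqcup_r\Delta_i(x^r,\cS_r)\Big\|_{(i)},
\]
where the systems $\cS_r$ are chosen independently. If the $x^r$ have disjoint supports, then
\begin{equation}\label{upper}
\Big\|\sum_r x^r\Big\|\leq 2\,\tn{(x^r)}\leq 2\Big(\sum_r\|x^r\|^2\Big)^{1/2}.
\end{equation}
Indeed, for each pair $(m,n)$ at most two of the differences $x^r_n-x^r_m$ are nonzero. Thus $\Delta_i(\sum_r x^r,\cS)$ is dominated by the sum of two subfamilies of $\bigsqcup_r\Delta_i(x^r,\cS)$, completed by zeros. The second inequality follows from (L1).

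\begin{pro}\label{bidual}
For every $x\in\widetilde Y$ we have $v_N(x)\to0$, and $\lambda(x)=\lim_n x_n$ exists in $Z$. The operator $\lambda:\widetilde Y\to Z$ is onto and has kernel $Y$. Moreover $Y^{**}$ is canonically isomorphic to $\widetilde Y$, and weak$^*$ convergence of bounded sequences is coordinatewise convergence.
\end{pro}

\begin{proof}
If $v_N(x)\not\to0$, there are an index $i$ and successive systems $\cS_1,\cS_2,\dots$ with $\inf_r\|\Delta_i(x,\cS_r)\|_{(i)}>0$. Their finite unions are systems, so this contradicts (L3). In particular $(x_n)$ is a Cauchy sequence.

A system contains at most one pair with $m\leq N<n$. Hence
\[
\|P_{[1,N]}x\|\leq2\|x\|,\qquad \|x-P_{[1,N]}x\|\leq v_N(x)+\sup_{n>N}\|x_n\|.
\]
It follows that $Y=\ker\lambda$ and that the coordinates form a finite dimensional decomposition of $Y$. If $z\in Z_N$, the sequence $z1_{[N,\infty)}$ has norm $\|z\|$ and limit $z$. Every element of $Z$ is the sum of an absolutely convergent series of such vectors, so $\lambda$ is onto.

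By \eqref{upper} the decomposition is shrinking. Therefore $Y^{**}$ is the space of sequences with $\sup_N\|P_{[1,N]}x\|<\infty$, with the stated weak$^*$ convergence; see \cite[Proposition 1.b.2]{LT}, whose proof applies to finite dimensional decompositions. This space is $\widetilde Y$.
\end{proof}

Let $(J_r)_{r\geq1}$ be a list of the finite intervals of positive integers in which each interval appears infinitely often. Let $R_0$ be the completion, for the norm $\tn{\cdot}$, of the finitely supported sequences $(x^r)$ with $x^r\in P_{J_r}Y$. We define
\[
R=\ell_2(R_0),\qquad X_A=Y\oplus_\infty R.
\]
The natural finite dimensional decomposition of $R_0$ is $1$-unconditional. It is shrinking by (L1) and boundedly complete by (L3). Thus $R$ is separable and reflexive, and clearly $R\cong R\oplus R\cong\ell_2(R)$.

The finite dimensional blocks of $R$ are indexed by pairs $(s,r)\in\N^2$, where $s$ indicates the copy of $R_0$. Call an injection $\alpha:\N^2\to\N^2$ \emph{admissible} if each $\alpha(s,r)$ has the form $(s,r')$ with $J_{r'}=J_r$. By the symmetry of the Lorentz norms, moving each block $\nu$ to the position $\alpha(\nu)$ defines an isometry $j_\alpha:R\to X_A$. It has a left inverse $q_\alpha:X_A\to R$ of norm one, which vanishes on $Y$ and on the blocks outside the range of $\alpha$.

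\section{The linear group of $X_A$}

In this section we write $X=X_A$. Since $R$ is reflexive, $\lambda$ identifies both $Y^{**}/Y$ and $X^{**}/X$ with $Z$. If $T$ is an operator on $X$ or on $Y$, then $T^{**}$ induces an operator $\sigma(T)$ on $Z$. The map $\sigma$ is a bounded unital homomorphism. By Gantmacher's theorem its kernel is the ideal of weakly compact operators. For $T\in\cL(X)$, the operator $\sigma(T)$ depends only on the corner $Y\to Y$ of $T$.

\begin{teo}\label{main}
Let $A$ be a separable unital Banach algebra. Then $\sigma$ restricts to a surjective group homomorphism $GL(X_A)\to A^\times$ which is a homotopy equivalence. More generally, $GL(X_A^n)\simeq GL_n(A)$ for every $n\geq1$.
\end{teo}

We divide the proof into four steps. The first two describe the operators on $X$.

\medskip
\noindent{\bf Step I.} $\sigma(\cL(X))=\sigma(\cL(Y))=A$.

\medskip
\noindent{\bf Step II.} Every weakly compact operator on $X$ factors through $R$.

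\medskip
Both are proved in the Appendix. Step II also applies to the weakly compact operators on a complemented subspace of $X$, since these can be extended by zero.

\medskip
\noindent{\bf Step III.} Every $a\in A^\times$ is the image under $\sigma$ of an element of $GL(X)$.

\begin{proof}[Proof of Step III]
Choose $T,S\in\cL(Y)$ with $\sigma(T)=a$ and $\sigma(S)=a^{-1}$. By Step II we have $1-ST=uv$ with $v:Y\to R$ and $u:R\to Y$. Define $\iota:Y\to X$ and $\rho:X\to Y$ by
\[
\iota y=(Ty,vy),\qquad \rho(y,r)=Sy+ur.
\]
Then $\rho\iota=1$, so $1-\iota\rho$ is a projection on $X$. Its corner $Y\to Y$ is $1-TS$, so this projection is weakly compact. By Step II its range $C$ is isomorphic to a complemented subspace of $R$, say $R\cong C\oplus C'$. Pe\l czy\'nski's decomposition method gives
\[
R\cong\ell_2(C)\oplus\ell_2(C')\cong C\oplus R.
\]
The map $(y,c)\mapsto\iota y+c$ is an isomorphism from $Y\oplus C$ onto $Y\oplus R$. Adding the identity of $R$, we obtain an isomorphism from $Y\oplus(C\oplus R)$ onto $Y\oplus(R\oplus R)$. After identifying both second summands with $R$, this is an automorphism of $X$ whose corner $Y\to Y$ is $T$.
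\end{proof}

\noindent{\bf Step IV.} The group $G=GL(X)\cap(1+\cW(X))$ is path connected and all its homotopy groups vanish.

\begin{proof}[Proof of Step IV]
We follow the scheme of Kuiper's proof \cite{Ku,Mi}. Let $g:S^k\to G$ be continuous, where $k\geq0$. We shall deform $g$ inside $G$ to the constant map $1$. We may assume that $g$ is piecewise affine, so that all the operators $g(s)-1$ lie in the convex hull of finitely many $T_1,\dots,T_N\in\cW(X)$. Fix $\epsilon>0$ with $\epsilon\sup_s\|g(s)^{-1}\|<1$.

We first find two copies of $R$ in general position. Let $Q_\nu$ be the projection of $X$ onto the block $\nu\in\N^2$. If $F\in\cL(X)$ has finite rank, then $\|Q_\nu F\|$ and $\|FQ_\nu\|$ tend to zero when the first coordinate of $\nu$ is fixed and the second tends to infinity. For $\|FQ_\nu\|$ this uses that the decomposition of $R_0$ is shrinking. Enumerate $\N^2$ as $\nu_1,\nu_2,\dots$. Choosing the values $\alpha(\nu_1),\beta(\nu_1),\alpha(\nu_2),\beta(\nu_2),\dots$ in turn, we obtain admissible injections with disjoint ranges such that
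\[
\|Q_{\beta(\nu_m)}T_lQ_{\alpha(\nu_n)}\|\leq\epsilon2^{-m-n}\qquad\text{for all } l,m,n.
\]
Put $j_1=j_\alpha$, $q_1=q_\alpha$, $j_2=j_\beta$ and $q_2=q_\beta$. Then $q_1j_1=q_2j_2=1$ and $q_1j_2=q_2j_1=0$. Summing the estimates above gives $\|q_2g(s)j_1\|\leq\epsilon$. Hence the homotopy $g-tj_2q_2gj_1q_1$, $0\leq t\leq1$, stays in $G$, and we may assume that $q_2gj_1=0$.

Now we make $g$ the identity on $j_1R$. The operators
\[
u=gj_1,\qquad v=q_1g^{-1}(1-j_2q_2)
\]
depend continuously on $s$ and satisfy $q_2u=0$, $vu=1$ and $vj_2=0$. Therefore $j_2v$, $(j_1-u)q_2$ and $j_2q_1$ have square zero. They are also weakly compact, so
\[
g_t=(1-tj_2q_1)\big(1+t(j_1-u)q_2\big)(1+tj_2v)\,g
\]
is a homotopy in $G$. When $t=1$, the three factors send $u$ successively to $u+j_2$, to $j_1+j_2$ and to $j_1$. Thus $g_1j_1=j_1$.

With respect to $X=X_1\oplus j_1R$, where $X_1=\ker q_1$, the operator $g_1$ is triangular. Contracting its off-diagonal entry to zero, we arrive at $h\oplus1$ with $h:S^k\to G(\cW(X_1))$. Again we may take $h$ piecewise affine. By Step II, and because finite powers of $R$ are isomorphic to $R$, we can then write $h(s)=1+b(s)c$, where $c:X_1\to R$ is fixed and $b(s):R\to X_1$ is continuous in $s$. On $X_1\oplus R$ we have
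\[
\begin{pmatrix}1&b\\0&1\end{pmatrix}
\begin{pmatrix}1+bc&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-c&1\end{pmatrix}
=
\begin{pmatrix}1&0\\-c&1\end{pmatrix}
\begin{pmatrix}1&0\\0&1+cb\end{pmatrix}
\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
So $f=1+cb$ takes values in $GL(R)$. Identify $j_1R$ with $\ell_2(R)$ and apply this identity to the first copy of $R$. Contracting the triangular factors shows that $g$ is homotopic in $G$ to
\[
1_{X_1}\oplus f\oplus1\oplus1\oplus\cdots.
\]

Finally, let $O_\theta$ be the rotation of $R\oplus R$ by the angle $\theta$. For $0\leq\theta\leq\pi/2$, the operators $(f\oplus1)O_\theta(f^{-1}\oplus1)O_\theta^{-1}$ join $1\oplus1$ to $f\oplus f^{-1}$. The same holds with $f^{-1}$ in place of $f$. Applying one such homotopy to infinitely many pairs of coordinates at once is continuous in norm. Hence on $\ell_2(R)$ we have
\[
f\oplus1\oplus1\oplus\cdots\ \sim\ f\oplus(f^{-1}\oplus f)\oplus(f^{-1}\oplus f)\oplus\cdots
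=(f\oplus f^{-1})\oplus(f\oplus f^{-1})\oplus\cdots\ \sim\ 1.
\]
These homotopies only change the operator on the reflexive summand $j_1R$, so they take place in $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Step I and the Bartle--Graves theorem, $\sigma:\cL(X)\to A$ has a continuous right inverse $\tau$. If $T\in GL(X)$, then $a\mapsto T+\tau(a)-\tau(\sigma(T))$ is a section of $GL(X)\to A^\times$ near $\sigma(T)$. Together with Step III, this shows that $GL(X)\to A^\times$ is a surjective locally trivial bundle with fibre $G$. By Step IV it is a weak homotopy equivalence, and therefore a homotopy equivalence.

Applied entrywise, $\sigma$ maps $\cL(Y^n)$ and $\cL(X^n)$ onto $M_n(A)$, and the operators in its kernel are weakly compact and factor through $R$. Since $X^n\cong Y^n\oplus R$, the proofs of Steps III and IV apply to $X^n$ without change.
\end{proof}

\section{Prescribed homotopy groups}

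By an \emph{infinite loop space} we mean a space of the homotopy type of a CW complex which is equivalent to $\Omega^\infty E$ for some spectrum $E$. We refer to \cite[Part III]{Ad} for spectra and Spanier--Whitehead duality.

\begin{teo}\label{loop}
Let $M$ be an infinite loop space such that $\pi_n(M)$ is countable for every $n\geq0$. Then there is a separable Banach space $X$ over $\K$ such that
\[
GL(X)\simeq\K^\times\times M,\qquad GL(X)/\K^\times\simeq M,\qquad GL(X^m)\simeq GL_m(\K)\quad(m\geq2).
\]
\end{teo}

In view of Theorem \ref{main}, we look for a separable Banach algebra $I$ with $G(I)\simeq M$. Put $\kappa=\dim_{\mathbb R}\K$. Give $M_d=M_d(\K)$ the Euclidean operator norm, and let $e$ be the first basis vector of $\K^d$. For $d\geq2$ consider the Banach algebra
\[
D_d=\{f\in C([0,1],M_d): f(0)=0,\ f(1)e=0\}.
\]
The group $G(D_d)$ consists of the paths in $GL_d(\K)$ which start at $1$ and end in the stabilizer of $e$. That is, it is the homotopy fibre of the inclusion of this stabilizer. Since evaluation at $e$ is a fibre bundle $GL_d(\K)\to\K^d\setminus\{0\}$, the map
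\[
\eta_d:G(D_d)\to\Omega(\K^d\setminus\{0\})\simeq\Omega S^{\kappa d-1},\qquad \eta_d(g)(t)=g(t)e,
\]
is a weak homotopy equivalence.

If $K$ is a finite pointed CW complex and $D$ is a Banach algebra, let $C_*(K,D)$ be the algebra of continuous functions $K\to D$ vanishing at the base point. Then $G(C_*(K,D))$ is the space $\Map(K,G(D))$ of pointed maps.

\begin{lem}\label{susp}
There is a contractive homomorphism $\Theta:D_d\to C_*(S^\kappa,D_{d+1})$ with the following property. Under $\eta_d$ and $\eta_{d+1}$, the induced map of groups corresponds, up to homotopy, to the map obtained by applying $\Omega$ to the suspension $S^{\kappa d-1}\to\Omega^\kappa S^{\kappa(d+1)-1}$.
\end{lem}

\begin{proof}
Write $S^\kappa=\K\cup\{\infty\}$ and $e'=e_{d+1}$, and regard $M_d$ as the upper left corner of $M_{d+1}$. For $|z|\leq1$ put $c=(1-|z|^2)^{1/2}$. Let $V_z$ be the isometry of $\K^{d+1}$ which fixes $e_2,\dots,e_d$ and satisfies
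\[
V_ze=ce+ze',\qquad V_ze'=-\bar ze+ce'.
\]
Note that $V_z^{-1}=V_{-z}$. For $f\in D_d$ define
\[
(\Theta f)(z)(t)=\begin{cases}
V_z^{-1}f(t)V_z, & |z|\leq1,\\
V_{z/|z|}^{-1}\,f\big((2-|z|)t\big)\,V_{z/|z|}, & 1\leq|z|\leq2,\\
0, & |z|\geq2.
\end{cases}
\]
We have $f(0)=0$, $f(1)e=0$ and $f(t)e'=0$ for all $t$. Hence $\Theta f$ is a continuous function with values in $D_{d+1}$, and $\Theta$ is a contractive homomorphism.

Suppose that $1+f\in G(D_d)$ and $\gamma=\eta_d(1+f)$. Then $\eta_{d+1}(1+(\Theta f)(z))$ is the loop $t\mapsto\psi(\gamma(t),z)$, where
\[
\psi(v,z)=V_z^{-1}(cv+ze')\quad\text{if }|z|\leq1,\qquad \psi(v,z)=e\quad\text{if }|z|\geq1.
\]
The map $\psi$ sends unit vectors to unit vectors, and $\psi(e,z)=e$. So it induces a pointed map $S^{\kappa d-1}\wedge S^\kappa\to S^{\kappa(d+1)-1}$, whose degree we now compute.

The equation $\psi(v,z)=-e$ means that $cv+ze'=-ce-ze'$, and its only solution is $(v,z)=(-e,0)$. Moreover
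\[
\psi(v,0)=v,\qquad \psi(-e,z)=(|z|^2-c^2)e+2cze',
\]
so this solution is a regular point. Thus the degree is $\pm1$. After composing with a reflection of $S^\kappa$ if necessary, it is $1$. Then $\psi$ is homotopic to the standard identification, whose adjoint is the suspension.
\end{proof}

We also need the continuity of the homotopy groups of $G(I)$ under inductive limits. This is a standard property (see \cite{T} for $C^*$-algebras), and we include the short argument.

\begin{lem}\label{limit}
Let $I$ be the Banach inductive limit of a sequence $I_1\to I_2\to\cdots$ of Banach algebras and contractive homomorphisms. Then $\varinjlim\pi_k(G(I_j))\to\pi_k(G(I))$ is bijective for every $k\geq0$.
\end{lem}

\begin{proof}
Let $g$ be a map from a compact space into $1+I_j$ whose values become invertible in $I^+$. For each point $s$ there are $l\geq j$ and $b\in1+I_l$ such that $\|g(s)b-1\|<1$ and $\|bg(s)-1\|<1$ in $I_l$. These inequalities persist near $s$. By compactness, $g$ takes values in $G(I_l)$ for all large $l$.

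A pointed map $S^k\to G(I)$ is homotopic to a piecewise affine one whose vertices come from some $1+I_j$. Lifting the vertices and applying the previous paragraph proves surjectivity. For injectivity, take a piecewise affine map $S^k\to G(I_j)$ which extends over the disc in $G(I)$. Approximate the extension in the same way, keeping its boundary values, and lift it to some $G(I_l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loop}]
Write $M\simeq\Omega^\infty E$, where $E$ is a connective CW spectrum. Since its homotopy groups are countable, we may assume that $E$ has countably many cells. Then $\Sigma E$ is the union of an increasing sequence of finite subspectra $E_j$.

By Spanier--Whitehead duality, $E_j$ is equivalent to a function spectrum $F(\Sigma^\infty K_j,\Sigma^\infty S^{n_j})$, where $K_j$ is a finite pointed CW complex. Here $(K_j,n_j)$ may be replaced by $(K_j\wedge S^r,n_j+r)$ for any $r\geq0$, which increases $2n_j-\dim K_j$ by $r$. The inclusion $E_j\subseteq E_{j+1}$ is dual to a stable map
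\[
h_j:K_{j+1}\to K_j\wedge S^{n_{j+1}-n_j}.
\]
Suspending $K_{j+1}$ sufficiently often at each stage, we arrange inductively that $h_j$ is an actual pointed map and that
\begin{equation}\label{range}
n_j=\kappa d_j-1\ \text{ with }\ 2\leq d_1<d_2<\cdots,\qquad 2n_j-\dim K_j\geq j.
\end{equation}

Put $I_j=C_*(K_j,D_{d_j})$. Applying Lemma \ref{susp} a total of $d_{j+1}-d_j$ times and composing with $h_j$ gives a contractive homomorphism $I_j\to I_{j+1}$. Let $I$ be the inductive limit. It is separable. We have maps
\[
G(I_j)\longrightarrow\Map(K_j,\Omega S^{n_j})\longrightarrow\Omega\,\Omega^\infty E_j,
\]
and by construction they commute up to homotopy with the connecting maps. The first one is a weak equivalence. By the Freudenthal theorem, $S^n\to\Omega^\infty\Sigma^\infty S^n$ is $(2n-1)$-connected. So the second one is $(2n_j-2-\dim K_j)$-connected, and this number tends to infinity by \eqref{range}. Therefore the mapping telescope of the groups $G(I_j)$ is weakly equivalent to $\Omega\,\Omega^\infty\Sigma E\simeq M$. By Lemma \ref{limit} it is also weakly equivalent to $G(I)$. Hence $G(I)\simeq M$.

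Let $A=I^+$ and $X=X_A$. Since $A^\times=\K^\times\times G(I)$, Theorem \ref{main} gives $GL(X)\simeq\K^\times\times M$. Furthermore $GL(X)$ is the direct product of $\K^\times$ and the subgroup $H=GL(X)\cap\sigma^{-1}(G(I))$, and $\sigma$ respects these products. Thus $GL(X)/\K^\times\cong H\simeq M$.

Finally let $m\geq2$. As a topological space, $GL_m(A)$ is the product of $GL_m(\K)$ and $G(M_m(I))$. The algebra $M_m(D_d)$ consists of the paths in $M_{md}$ which start at $0$ and end at a matrix vanishing on $m$ fixed basis vectors. As before, $G(M_m(D_d))$ is weakly equivalent to the loop space of the Stiefel manifold of $m$-frames in $\K^{md}$. This manifold is $(\kappa(md-m+1)-2)$-connected, and $md-m+1\geq2d-1$. By \eqref{range}, $G(M_m(I_j))$ is $(j-3)$-connected. Lemma \ref{limit} shows that $G(M_m(I))$ is contractible, and Theorem \ref{main} gives $GL(X^m)\simeq GL_m(\K)$.
\end{proof}

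\begin{cor}\label{groups}
Let $(G_n)_{n\geq0}$ be any sequence of countable abelian groups.
\begin{enumerate}
\item There is a separable real Banach space $X$ with $\pi_n(GL(X))\cong G_n$ for every $n\geq1$, and $\pi_0(GL(X))\cong\mathbb Z/2\oplus G_0$.
\item There is a separable complex Banach space $X$ with $\pi_n(GL(X))\cong G_n$ for every $n\neq1$, and $\pi_1(GL(X))\cong\mathbb Z\oplus G_1$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{loop} to the wedge $E=\bigvee_n\Sigma^nHG_n$ of Eilenberg--MacLane spectra. The identification of $\pi_0$ respects the group structures, because $\eta_d$ takes products to concatenations of loops up to homotopy.
\end{proof}

In particular, a single cohomology class of any positive degree, together with a line bundle, can be a complete invariant for bundles with a fixed fibre.

\begin{cor}
Let $\Gamma$ be a countable abelian group and $n\geq1$. There is a separable real Banach space $X$ such that, for every CW complex $B$, the isomorphism classes of bundles over $B$ with fibre $X$ and structure group $GL(X)$ correspond bijectively to $H^1(B;\mathbb Z/2)\times H^n(B;\Gamma)$.
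\end{cor}

\begin{proof}
Take $M=K(\Gamma,n-1)$. We saw that $GL(X)=\mathbb R^\times\times H$ as topological groups, with $H\simeq M$. Hence the classifying space of $GL(X)$ is weakly equivalent to $K(\mathbb Z/2,1)\times K(\Gamma,n)$.
\end{proof}

\section{Questions and Observations}

Theorem \ref{loop} does not describe all the homotopy types of linear groups, and Theorem \ref{main} provides others. For example, let $A=C(SU(2)\times SU(2),M_2(\mathbb C))$. The commutator of the two coordinate functions is not in the identity component of $A^\times$, by a theorem of H. Samelson \cite{S}; see also \cite{Y}. Thus $\pi_0(GL(X_A))$ is not abelian. We have not been able to answer the following question.

\medskip
\noindent{\bf Question 1.} Is every countable group isomorphic to $\pi_0(GL(X))$ for some Banach space $X$?

\medskip
The factor $\K^\times$ in Theorem \ref{loop} comes from the character of $I^+$. It splits off whenever $\cL(X)$ has a character with values in $\K$, so removing it would require algebras of a different kind.

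\medskip
\noindent{\bf Question 2.} Can the summands $\mathbb Z/2$ and $\mathbb Z$ be omitted in Corollary \ref{groups}?

\medskip
Our method depends on the quotient $X^{**}/X$.

\medskip
\noindent{\bf Question 3.} Can the spaces in Corollary \ref{groups} be chosen reflexive?

\section{Appendix}

We give here the proofs of Steps I and II.

\subsection{Proof of Step I}

It is enough to show that $\sigma(\cL(Y))=A$. Let $T\in\cL(Y)$. To see that $\sigma(T)\in A$, it suffices by Lemma \ref{six} and density to fix $i$ and $z\in N_i\cap Z_{n_0}$, with $n_0\geq1$, and to prove that $z'=\sigma(T)z$ belongs to $N_i$.

The vectors $u^m=z1_{[n_0,m]}$ converge weak$^*$ to $u=z1_{[n_0,\infty)}$. So we have three limits:
\[
\lim_m(Tu^m)_n=(T^{**}u)_n,\qquad \lim_n(T^{**}u)_n=z',\qquad \lim_n(Tu^m)_n=0.
\]
Fix $N\geq1$ and $\epsilon>0$. Choosing $n_1,m_1,n_2,m_2,\dots,n_{N+1}$ in this order, we find increasing sequences $(n_k)$ and $(m_l)$, with $m_1\geq n_0$, such that
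\[
\|(Tu^{m_l})_{n_k}-z'\|<\epsilon\quad\text{if }k\leq l,\qquad
\|(Tu^{m_l})_{n_k}\|<\epsilon\quad\text{if }k>l.
\]

Let $x=\sum_{l=1}^N(-1)^lu^{m_l}$. This sequence takes only the values $0$ and $(-1)^Nz$, and it changes value at most $N+1$ times. Since $p_i(z)=0$,
\[
\|x\|\leq\|z\|\max_{l\neq i}\phi_l(N+1)\leq2\|z\|\max_{l\neq i}\phi_l(N).
\]
On the other hand, for $1\leq k\leq N$ the vector $(Tx)_{n_k}-(Tx)_{n_{k+1}}$ is within $2N\epsilon$ of $(-1)^kz'$. Hence $\|Tx\|\geq(p_i(z')-2N\epsilon)\phi_i(N)$. Letting $\epsilon\to0$, we obtain
\[
p_i(z')\,\phi_i(N)\leq2\|T\|\,\|z\|\max_{l\neq i}\phi_l(N)\qquad\text{for every }N.
\]
By (L2), $p_i(z')=0$.

For the reverse inclusion, let $a$ be one of the elements $a_l$. For $n\geq0$ let $\theta(n)$ be the largest $k\leq n$ such that $aZ_k\subseteq Z_n$. The function $\theta$ is non-decreasing and tends to infinity. It takes a system to a system, once the pairs with equal entries are discarded. Since $p_i(az)\leq p_i(z)$, the formula
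\[
(T_ax)_n=a\,x_{\theta(n)}
\]
defines an operator of norm at most one on $Y$. By weak$^*$ continuity $T_a^{**}$ is given by the same formula, so $\sigma(T_a)=a$. Every element of the unit ball of $A$ can be written as $\sum_{k\geq0}2^{-k}a_{l_k}$, and it is then the image of $\sum_{k\geq0}2^{-k}T_{a_{l_k}}$.\qed

\subsection{Proof of Step II}

Three of the four corners of an operator on $Y\oplus R$ obviously factor through $R$, and $R\cong R\oplus R$. So we only have to treat a weakly compact $T\in\cL(Y)$.

We begin with an argument of N. Kalton \cite{Ka}. Let $F_n:Y\to Z$ be the finite rank operator $F_nx=(Tx)_n$. The functions
\[
(x,z^*)\mapsto z^*\big((T^{**}x)_n\big)
\]
are continuous and uniformly bounded on the product of the weak$^*$ compact balls of $Y^{**}$ and $Z^*$. They tend to zero pointwise, because $T^{**}Y^{**}\subseteq Y$. By dominated convergence they form a weakly null sequence in the space of continuous functions, and by Mazur's theorem some successive convex combinations of them tend to zero uniformly. Thus there are a partition of the positive integers into finite intervals $L_1<L_2<\cdots$ and probability vectors $\mu_k$ on $L_k$ such that
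\[
\Big\|\sum_{n\in L_k}\mu_k(n)F_n\Big\|\leq2^{-k}.
\]

Let $\|x\|\leq1$ and $y=Tx$. Fix $l\leq l'$ and put $N=\min L_l$. For any choice of points $n_k\in L_k$ we have
\[
p_i(y_{n_k})\leq\max_{n\in L_k}p_i(y_{n_k}-y_n)+2^{-k}.
\]
Pairs at which these maxima are attained lie in successive intervals, so the non-degenerate ones form a system. Consequently
\begin{equation}\label{points}
\big\|(p_i(y_{n_k}))_{l\leq k\leq l'}\big\|_{(i)}\leq v_N(y)+2^{1-l}.
\end{equation}

Now let $\cS_k$, $l\leq k\leq l'$, be arbitrary systems, and consider the entries of $\Delta_i(P_{L_k}y,\cS_k)$. Those which come from pairs contained in $L_k$ are increments of $y$. As $k$ varies, all these pairs form one system in $[N,\infty)$. For each $k$ there are at most two other nonzero entries, and they have the form $p_i(y_n)$ with $n\in L_k$. Using \eqref{points} twice, we conclude that
\[
\tn{(P_{L_k}y)_{l\leq k\leq l'}}\leq3v_N(y)+2^{2-l}.
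\]
The right hand side is at most $3\|T\|+2$, and it tends to zero as $l\to\infty$ by Proposition \ref{bidual}.

Choose $r_k$ with $J_{r_k}=L_k$. The last estimate shows that placing $P_{L_k}Tx$ in the coordinate $r_k$, for every $k$, defines a bounded operator $V:Y\to R_0$. By \eqref{upper}, the formula $U(x^r)_r=\sum_kx^{r_k}$ defines a bounded operator $U:R_0\to Y$. Since $T=UV$ and $R_0$ is complemented in $R$, the operator $T$ factors through $R$.\qed

\end{document}
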